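\documentclass[11pt,fleqn,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,bbm,times}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\1}{\mathbbm{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Hydrodynamics of the condensed phase in the chipping model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the hydrodynamic limit of the chipping model of Majumdar, Krishnamurthy and Barma in all dimensions $d\geq 2$, for arbitrary continuous initial profiles, including those that exceed the critical density. The limit is not a closed equation for the density. On a torus of side $\ell$ the condensed phase consists of clusters of size $\ell^2$, or $\ell^2/\log\ell$ for $d=2$. Their size distribution obeys a Smoluchowski equation with diffusion and evaporation, coupled to a nonlinear diffusion equation for the bulk. All coefficients are explicit, although the stationary measures of the model are not. We show that this system is well posed and leads to a universal coarsening law, and that the equation predicted by local equilibrium fails whenever the initial profile crosses the critical density. The proof compares the particle system in $H^{-1}$ with coalescing random walks driven by the same noise.
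\end{abstract}

\section{Introduction}

Stochastic particle systems with a conserved mass can condense: above a critical density, a finite fraction of the particles leaves a homogeneous bulk and gathers on a vanishing fraction of the sites. For models with product measures the stationary state is well understood \cite{AL,CG}. In particular, Jatuviriyapornchai, Chleboun and Grosskinsky \cite{JCG} used size-biased sampling to show that the condensed phase of the inclusion process has a non-trivial size distribution of its own. They noted that for the dynamics of that process in the thermodynamic limit only heuristics were available.

Rigorous results on the dynamics of condensation now cover fixed lattices \cite{GRV,BCL}, the complete graph \cite{CGG}, and finitely many condensates moving on an otherwise empty ring \cite{KL}. The basic macroscopic question is how a density profile evolves when part of it lies above the critical density, so that the two phases coexist and exchange mass. For zero-range processes the hydrodynamic limit is proved in \cite{Sta} for subcritical profiles. For general profiles, local equilibrium suggests a single diffusion equation in which the contribution of the bulk is frozen at the critical density. Rafferty, Chleboun and Grosskinsky \cite{RCG} observed that monotone condensing systems would be natural candidates for stronger hydrodynamic results, but that the known examples lack explicit stationary measures.

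The best known such example is the chipping model \cite{KR,MKB}, where clusters hop, merge on contact and lose single particles at rate $w$. Mean-field theory gives the critical density $\rho_c=\sqrt{1+w}-1$. Rajesh and Majumdar \cite{RM}, assuming that the second moment is subextensive in the fluid phase, derived the same value in every dimension from an exact equation for two-point correlations. Transport coefficients have been computed heuristically in \cite{CCD}.

In this paper we establish the hydrodynamic limit of the chipping model for $d\geq 2$ on both sides of $\rho_c$, and find that local equilibrium gives the wrong answer. Condensed clusters grow and evaporate on the same time scale on which the density diffuses. Their whole size distribution therefore survives in the limit, and solves a spatially extended version of the Lifshitz--Slyozov equation with encounters \cite{LS}. The scaling is the one at which many small absorbers produce a zeroth-order term in homogenization \cite{CM}. Here the dynamics selects this scaling by itself, from initial data without any clusters.

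The proof uses three known ideas: the two-point equation of \cite{RM}, the $H^{-1}$ method \cite{CY,FS}, and the corrector technique for deriving Smoluchowski's equation \cite{LN,HR}. The new step is to subtract from the configuration a system of evaporating coalescing walks that follows the same hopping events. The quadratic terms produced by large clusters then cancel in the evolution of the $H^{-1}$ norm, and what remains has a sign. This replaces the two-block estimate, and requires only one inequality for stationary measures.

Section \ref{sec:setting} introduces the model and the limit equation. The main theorem is stated and proved in Section \ref{sec:main}. In Section \ref{sec:cons} we derive the coarsening law and the failure of one-phase hydrodynamics, and Section \ref{sec:dis} contains a discussion. Appendices \ref{appa} and \ref{appb} treat stability and existence for the limit equation.

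\section{Mathematical setting\label{sec:setting}}

\subsection{The chipping model}

Fix $d\geq 2$ and $w>0$. Let $\Lambda=(\Z/\ell\Z)^d$, with $L=\ell^d$ sites. Let $p(x)=1/(2d)$ for $|x|=1$ and $p(x)=0$ otherwise, and write $\Delta\xi_x=\sum_y p(y)(\xi_{x+y}-\xi_x)$. For $\eta\in\N_0^\Lambda$ put $u_x=w\1_{\eta_x>0}$. The chipping model has generator
\begin{equation}\label{gen}
\Lcal F(\eta)=\sum_{x,y}p(y-x)\Big(F\big(\eta+\eta_x(\delta_y-\delta_x)\big)-F(\eta)+u_x\big[F(\eta+\delta_y-\delta_x)-F(\eta)\big]\Big)\ ,
\end{equation}
and $\eta(t)$ denotes the accelerated process with generator $\ell^2\Lcal$. We construct it from independent Poisson processes of \textbf{hopping arrows} and \textbf{chipping arrows} from $x$ to $y$, with rates $\ell^2p(y-x)$ and $w\ell^2p(y-x)$. A hopping arrow moves all the mass at $x$, and a chipping arrow moves one particle if there is one. Both maps preserve the coordinatewise order.

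The macroscopic space is the unit torus $\T$, with $\A=\frac{1}{2d}\sum_i\partial_i^2$. Functions on $\Lambda$ are identified with step functions on $\T$, and for continuous $\phi$ on $\T$ we write $\phi_x=\phi(x/\ell)$. A bar denotes the spatial average. Given a continuous profile $\rho_0\geq 0$, we assume throughout that
\begin{equation}\label{init}
\mbox{the }\eta_x(0)\mbox{ are independent, with mean $\rho_0(x/\ell)$ and uniformly bounded variance.}
\end{equation}
Such data are dominated by i.i.d.\ variables with tail $1\wedge Cm^{-2}$. Monotonicity and conservation of mass then give
\begin{equation}\label{mean}
\E[\eta_x(t)]\leq C\quad\mbox{for all }x,\ t\mbox{ and }\ell\ .
\end{equation}
Constants $C$ never depend on $\ell$ or on the parameter $\kappa$ introduced next.

\subsection{The Green function and the cluster scale}

Let $p_s$ and $h_s$ be the heat kernels of $\Delta$ and $\A$. The Green function $G=\int_0^\infty(p_s-1/L)\,ds$ has mean zero and satisfies $-\Delta G=\delta_0-1/L$. We define
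\begin{equation}\label{scale}
\Gamma=G(0)\ ,\qquad M=\ell^2/\Gamma\ ,\qquad \langle\xi,\xi'\rangle_{-1}=\frac{1}{L\ell^2}\sum_{x,y}G(x-y)\xi_x\xi'_y\ .
\end{equation}
For $d\geq 3$, $1/\Gamma$ converges to the escape probability of simple random walk, and for $d=2$ we have $\Gamma\simeq\frac2\pi\log\ell$. In both cases $\ell\ll M\ll L$. On $\T$ we use the analogous form $\langle\cdot,\cdot\rangle_{-1}$ with kernel $\int_0^\infty(h_s-1)\,ds$.

For $\kappa\in(0,1]$ the short-range part of $G$ is $g=\int_0^{\kappa\ell^2}p_s\,ds\geq 0$. It satisfies $\Delta g=p_{\kappa\ell^2}-\delta_0$ and $\sum_x g(x)=\kappa\ell^2$. By the local limit theorem, uniformly in $x$ as $\ell\to\infty$,
\begin{equation}\label{llt}
Lp_{\kappa\ell^2}(x)-h_\kappa(x/\ell)\to 0\ ,\qquad \frac{L}{\ell^2}(G-g)(x)-\mathcal G_\kappa(x/\ell)\to 0\ ,
\end{equation}
where $\mathcal G_\kappa=\int_\kappa^\infty(h_s-1)\,ds-\kappa$. Hence $g(0)/\Gamma\to1$. Letting $\kappa\to0$ also shows that $\langle\cdot,\cdot\rangle_{-1}$ converges along uniformly bounded, weakly convergent sequences. Put $b=g/g(0)\leq1$. From $\|\nabla p_s\|_1\leq C/\sqrt s$ and $\sum_x g(-\Delta g)\leq g(0)$ we get, for large $\ell$ and with unnormalized lattice norms,
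\begin{equation}\label{bb}
\|b\|_1\leq C\kappa M\ ,\qquad \|\nabla b\|_1\leq C\sqrt\kappa\,M/\ell\ ,\qquad \|\nabla b\|_2^2\leq CM/\ell^2\ .
\end{equation}

Finally, let $\tau$ be the meeting time of two independent rate-one walks started at distance $y$, and let $\pi(s)=P_y[\tau>s]$ for $|y|=1$. The backward equation gives $\sum_yP_y[\tau\leq s]=1+2\int_0^s\pi$. The strong Markov property gives $P_y[\tau\leq s]\int_0^sp_{2r}(0)\,dr\leq\int_0^{2s}p_{2r}(y)\,dr$. Summing over $y$ with $s=T\ell^2$, we obtain for each fixed $T$
\begin{equation}\label{meet}
\int_0^T\pi(t\ell^2)\,dt\leq C/\Gamma\ .
\end{equation}

\subsection{The two-phase equation}

With $\rho_c=\sqrt{1+w}-1$, define
\begin{equation}\label{coef}
z(r)=\frac{r(w-r)}{1+r}\ ,\qquad \Phi(r)=r+z(r)=\frac{(1+w)r}{1+r}\ ,\qquad V(r)=w-2r-z(r)\ .
\end{equation}
The function $z$ is concave on $[0,\infty)$ with its maximum at $\rho_c$, and $V(r)=(1+r)z'(r)$. So $V$ decreases from $w$ to $0$ on $[0,\rho_c]$.

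The macroscopic state consists of a bulk density $\theta(t,x)\in[0,\rho_c]$ and a measure $f(t,x,dm)$ on $(0,\infty)$, the density of clusters of size $mM$. We write $\langle\varphi,f\rangle=\int\varphi\,df$ and
\[
n=\langle 1,f\rangle\ ,\qquad a=\langle m,f\rangle\ ,\qquad q=\langle m^2,f\rangle\ ,\qquad \rho=\theta+a\ .
\]
The \textbf{two-phase equation} is
\begin{align}
\partial_t\theta&=\A\Phi(\theta)+V(\theta)\,n\ ,\label{bulk}\\
\partial_tf&=\A f+V(\theta)\,\partial_mf+f*f-2nf\ ,\label{clus}
\end{align}
with convolution in $m$. Informally, a large cluster loses particles at rate $w$ and gains them at rate $2\theta+z(\theta)$, and a fraction $1/\Gamma$ of this exchange is permanent.

Let $\Tcal$ be the set of $\varphi\in C^1([0,\infty))$ with $\varphi(0)=0$ and $\varphi'$ of compact support, and put $\tilde\varphi(m,m')=\varphi(m+m')-\varphi(m)-\varphi(m')$. For a continuous speed $v(t,x)\in[0,w]$ in place of $V(\theta)$, the weak form of \eqref{clus} is
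\begin{equation}\label{weak}
(\partial_t-\A)\langle\varphi,f\rangle=-v\langle\varphi',f\rangle+\langle\tilde\varphi,f\otimes f\rangle\quad\mbox{for all }\varphi\in\Tcal\ .
\end{equation}
By the Stone--Weierstrass theorem, $\tilde\varphi$ is a uniform limit of finite sums of products $\varphi_1(m)\varphi_2(m')$ with $\varphi_i\in\Tcal$. We use this whenever we pass to the limit in the last term.

\begin{defn}\label{sol}
A \textbf{regular solution} of \eqref{weak} on a compact time interval is a distributional solution for which $n$ and $a$ are bounded and each $\langle\varphi,f\rangle$, $\varphi\in\Tcal$, is continuous in $(t,x)$. A regular solution of the two-phase equation is a pair $(\theta,f)$ where $\theta$ is continuous with values in $[0,\rho_c]$ and solves \eqref{bulk} in distributions, and $f$ is a regular solution of \eqref{weak} with $v=V(\theta)$.

A \textbf{solution with initial profile} $\rho_0$ is defined for $t>0$, is regular on every $[\delta,T]$ with $\delta>0$, has bounded $a$, and satisfies $\rho(t)\to\rho_0$ weakly and $\bar q(t)\to0$ as $t\downarrow0$.
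\end{defn}

Regular solutions of \eqref{weak} satisfy $(\partial_t-\A)a=-vn$ (Appendix \ref{appa}). Therefore
\begin{equation}\label{total}
\partial_t\rho=\A\big(\rho+z(\theta)\big)\ ,
\end{equation}
and $\bar\rho$ is conserved.

\section{Condensation on the diffusive scale\label{sec:main}}

We will find the following regimes, depending on the initial profile.
\begin{enumerate}
\item $\rho_0\leq\rho_c$: no condensed phase appears, and $\partial_t\rho=\A\Phi(\rho)$.
\item $\rho_0\geq\rho_c$: the bulk is critical at all positive times, and clusters merge without evaporating.
\item $\rho_0$ crosses $\rho_c$: the bulk is strictly subcritical everywhere, even where $\rho>\rho_c$, and the equation for $\rho$ does not close.
\end{enumerate}
All three are covered by our main result.

\begin{thm}\label{main}
For every continuous $\rho_0\geq0$ the two-phase equation has a unique solution $(\theta,f)$ with initial profile $\rho_0$. Under \eqref{init}, the following holds as $\ell\to\infty$ for all $T>0$ and $\phi\in C(\T)$.
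\begin{enumerate}
\item[(a)] Density: for every $t>0$,\ \ $\frac1L\sum_x\phi_x\eta_x(t)\to\int\phi\,\rho(t)$ in probability.
\item[(b)] Condensed phase: for every $\varphi\in C_c((0,\infty))$,
\[
\int_0^T\E\bigg|\frac ML\sum_x\phi_x\,\varphi\Big(\frac{\eta_x(t)}{M}\Big)-\int\phi\,\langle\varphi,f(t)\rangle\bigg|\,dt\to0\ .
\]
For $d\geq3$ the integrand tends to zero at every $t>0$.
\item[(c)] Bulk: weakly on $[0,T]\times\T$ we have $\P[\eta_x(t)>0]\to z(\theta)/w$, and $\E[\eta_x(t)\wedge K]\to\theta$ when $\ell\to\infty$ is followed by $K\to\infty$. (Either upper or lower limits may be taken in $\ell$.)
\end{enumerate}
\end{thm}

This has a simple reading in terms of size-biased sampling \cite{JCG}. Pick a time uniformly in $[0,T]$ and a particle uniformly at random, and let $\tilde\eta_1$ be the occupation number at its site. Either $\tilde\eta_1$ is of order one, with probability the space-time average of $\theta/\bar\rho_0$, or $\tilde\eta_1/M$ is distributed as the space-time average of $mf(dm)/\bar\rho_0$. The two weights add up to one, so no mass is carried by any other scale.

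\subsection{Equation of state for the bulk\label{sec:eos}}

The only static input is a one-sided version of the relation found in \cite{RM}. The point is that it holds without assuming a finite second moment.

\begin{prop}\label{eos}
Let $\nu$ be a translation invariant probability measure on $\N_0^{\Z^d}$ with $r=\nu[\eta_0]<\infty$, such that $\nu[\Lcal F]=0$ for all bounded local $F$. Then $\nu[u_0]\leq z(r)$.
\end{prop}

\begin{proof}
By truncation and dominated convergence, $\nu[\Lcal F]=0$ extends to every local $F\geq0$ for which the rate-weighted sum of the absolute jumps of $F$ is integrable.

Let $\bar\eta^j$ be the average of $\eta$ over $\{-j,\ldots,j\}^d$, and let $\bar\eta$ be its limit, which exists by the ergodic theorem. Only jumps across the boundary of this box change $\bar\eta^j$. So for bounded Lipschitz $\chi$ and bounded local $F$, the difference $\Lcal(F\chi(\bar\eta^j))-\chi(\bar\eta^j)\Lcal F$ is $O(1/j)$ in $L^1(\nu)$, and hence $\nu[\chi(\bar\eta)\Lcal F]=0$. Thus almost every conditional law of $\nu$ given $\bar\eta$ satisfies the assumptions. Since $z$ is concave, we may assume that $\bar\eta=r$ almost surely.

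Write $\sigma=\nu[u_0]$ and define $H:\Z^d\to[0,\infty]$ by
\[
H(0)=wr-\sigma\ ,\qquad H(x)=\nu[\eta_0\eta_x]+\tfrac12\nu[\eta_0u_x+u_0\eta_x]\quad\mbox{for }x\neq0\ .
\]
We show that $H$ is finite and harmonic. Stationarity for $\varphi(\eta_0)$ with $\varphi(m)=m^2-((m-K)^+)^2$, together with translation invariance, gives
\[
\sum_yp(y)\,\nu\Big[\tilde\varphi(\eta_0,\eta_y)+u_y\big(\varphi(\eta_0+1)-\varphi(\eta_0)\big)\Big]=\nu\Big[u_0\big(\varphi(\eta_0)-\varphi(\eta_0-1)\big)\Big]\ .
\]
All terms are non-negative and increasing in $K$. Letting $K\to\infty$ yields $2\sum_yp(y)H(y)+\sigma=2wr-\sigma$. So $H$ is finite at the neighbours of $0$, and $\Delta H(0)=0$.

Next let $x,x'\neq0$ be neighbours and $F=(\eta_0\eta_{x'})\wedge K$. The jumps that can change $F$ have bounded total rate, and after a hop from $x$ to $x'$ the value of $F$ is at least the previous value of $(\eta_0\eta_x)\wedge K$. Stationarity and $K\to\infty$ give $\nu[\eta_0\eta_x]\leq C\nu[\eta_0\eta_{x'}]$. By induction $H$ is finite everywhere.

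For $x\neq0$, the jumps of $\eta_0\eta_x$ involve only products over distinct sites and linear terms, so $\nu[\Lcal(\eta_0\eta_x)]=0$. Expanding \eqref{gen}, and using $\nu[u_0(\eta_0-1)]=H(0)$ for chips between $0$ and $x$, this reads
\[
0=2\Big(\sum_{y\neq0}p(x-y)H(y)+p(x)H(0)-H(x)\Big)=2\Delta H(x)\ .
\]
Non-negative harmonic functions on $\Z^d$ are constant \cite{Spi}. Averaging $H$ over large boxes and using Fatou's lemma,
\[
wr-\sigma\geq\nu\big[\eta_0(\bar\eta+\bar u)\big]=r(r+\sigma)\ ,
\]
which is equivalent to $\sigma\leq z(r)$.
\end{proof}

By \eqref{mean}, every sequence $\ell\to\infty$ has a subsequence along which
\begin{equation}\label{subseq}
\E[u_x(t)]\to\sigma(t,x)\ ,\qquad \E[\eta_x(t)\wedge K]\to B_K(t,x)\quad\mbox{for all }K\in\N\ ,
\end{equation}
weakly$^*$ in $L^\infty$. We fix such a subsequence for the rest of the section, and put $B=\sup_KB_K\leq C$. Since $\partial_t\E[\eta]=\ell^2\Delta\E[\eta+u]$, we also have $\E[\eta(t)]\to R(t)$ weakly for every $t$, where $\partial_tR=\A(R+\sigma)$ and $R(0)=\rho_0$.

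Consider the configuration seen from a uniformly chosen point of a macroscopic space-time box. Its laws are tight by \eqref{mean}, and they give $\Lcal F$ expectation $O(\ell^{-2})$ for bounded local $F$. Any limit point $\nu$ therefore satisfies the assumptions of Proposition \ref{eos}, with $\nu[u_0]$ and $\nu[\eta_0]$ equal to the averages of $\sigma$ and $B$ over the box. Lebesgue's differentiation theorem gives
\begin{equation}\label{oneblock}
\sigma\leq z(B)\quad\mbox{almost everywhere.}
\end{equation}

\subsection{Evaporating coalescing walks\label{sec:aux}}

Fix a continuous speed $v:[0,T]\times\T\to[0,w]$. Fix also initial data $f_0$ with bounded $n_0$ and $a_0$, with $\bar q_0<\infty$, and with $\langle\varphi,f_0\rangle$ continuous for $\varphi\in\Tcal$. Independently of $\eta(0)$ and of the arrows, take a Poisson process on $\T\times(0,\infty)$ with intensity $\frac LMf_0(x,dm)\,dx$. For each of its points $(x,m)$ put mass $mM$ on the site $\lfloor\ell x\rfloor$. This defines $\mu(0)$.

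The field $\mu(t)$ is moved by the hopping arrows of $\eta$ and ignores the chipping arrows. Between arrows it evaporates according to
\[
\dot\mu_x=-Mv_x\1_{\mu_x>0}\ .
\]
We write $m_x=\mu_x/M$. Let $\X_t$ be the image of the initial support under the hopping arrows. It is a system of coalescing walks and contains the support of $\mu(t)$.

\begin{prop}\label{smol}
Equation \eqref{weak} has a unique regular solution $f$ with $f(0)=f_0$. For $\phi\in C(\T)$, $t\leq T$, and $\varphi\in\Tcal$ or $\varphi(m)=m$,
\begin{equation}\label{lln}
Y_t:=\frac ML\sum_x\phi_x\varphi(m_x(t))\to\int\phi\,\langle\varphi,f(t)\rangle\quad\mbox{in }L^2(\P)\ .
\end{equation}
Moreover $\frac ML\sum_x\phi_xv_x\1_{m_x>0}\to\int\phi\,vn$ in $L^2(dt\otimes\P)$.
\end{prop}

\begin{proof}
Uniqueness is shown in Appendix \ref{appa}. Existence will follow from the convergence.

\emph{Correlations.} Distinct sites $x_1,\ldots,x_j$ lie in $\X_t$ only if $j$ initial points reach them without meeting. Independent walks killed on meeting have a symmetric transition kernel. So the probability of this event is at most $(\sup n_0/M)^j$ times the probability that independent walks started from $x_1,\ldots,x_j$ do not meet by time $t\ell^2$. With \eqref{meet},
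\begin{equation}\label{corr}
\begin{split}
&\P[x_1,\ldots,x_j\in\X_t]\leq\Big(\frac{\sup n_0}{M}\Big)^j\ ,\\
&\int_0^T\P[x_1,\ldots,x_j\in\X_t]\,dt\leq\frac{C_j}{\Gamma M^j}\quad\mbox{if }|x_1-x_2|=1\ .
\end{split}
\end{equation}
Also $Z=\frac ML|\X_0|$ has bounded moments of all orders.

\emph{Martingale equation.} Let $\phi$ be smooth and $\varphi\in\Tcal$. Dynkin's formula gives
\begin{equation}\label{dyn}
Y_t=Y_0+\int_0^t\frac ML\sum_x\Big(\ell^2\Delta\phi_x\,\varphi(m_x)-\phi_xv_x\varphi'(m_x)\1_{m_x>0}\Big)ds+\int_0^tQ_s\,ds+\mathcal M_t\ ,
\end{equation}
where $\mathcal M$ is a martingale and
\[
Q=\frac{\ell^2M}{L}\sum_{x,y}p(x-y)\phi_y\tilde\varphi(m_x,m_y)\ .
\]
A hop without collision changes $Y$ by $O(M/(L\ell))$. There are at most $|\X_0|$ collisions, and each changes $Y$ by $O(M/L)$. So $\E[\mathcal M_T^2]\leq CM/L\to0$. By \eqref{corr}, $\E\int_0^T|Q|\leq C$.

\emph{The collision term.} Let $Q^\kappa$ be defined like $Q$, but with the sum restricted to $x\neq y$ and with $p$ replaced by $p_{\kappa\ell^2}/g(0)$. We claim that
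\begin{equation}\label{stoss}
\limsup_{\ell\to\infty}\E\Big|\int_0^t(Q_s-Q_s^\kappa)\,ds\Big|\leq C\sqrt\kappa\ .
\end{equation}
We use the corrector
\[
\Psi=\frac ML\sum_{x,y}b^\circ(x-y)\phi_y\tilde\varphi(m_x,m_y)\ ,\qquad b^\circ=b-\delta_0\ .
\]
By \eqref{bb} and \eqref{corr}, $\E|\Psi|\leq C\|b\|_1/M\leq C\kappa$. Off the origin $\Delta b^\circ=p_{\kappa\ell^2}/g(0)-p$. Hence the drift of $\Psi$ is $2(Q^\kappa-Q)$ plus three error terms, whose time integrals we bound in $L^1(\P)$.
\begin{itemize}
\item The variation of $\phi$ contributes at most $C(\|b\|_1+\ell\|\nabla b^\circ\|_1)/M\leq C(\sqrt\kappa+\ell/M)$.
\item Evaporation contributes at most $C\|b\|_1/M\leq C\kappa$, since $\tilde\varphi$ is Lipschitz.
\item When $x$ hops onto $x'\in\X$, the terms involving a third walker change by an extra amount of at most $C\frac ML\sum_{y\in\X\setminus\{x,x'\}}b(x'-y)$. By \eqref{corr} this contributes at most $C\ell^2M\|b\|_1/(\Gamma M^3)\leq C\kappa$.
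\end{itemize}
It remains to bound the martingale part of $\Psi$. A hop from $x$ to $x'$ changes $\Psi$ by at most
\[
C\frac ML\bigg(\sum_{y\in\X\setminus\{x,x'\}}\beta(y)+\1_{x'\in\X}\Big(1+\sum_{y\in\X\setminus\{x,x'\}}b(x'-y)\Big)\bigg)\ ,
\]
where $\beta(y)=|b(x'-y)-b(x-y)|+b(x'-y)/\ell$. By \eqref{bb}, $\|\beta\|_1\leq CM/\ell$ and $\|\beta\|_2^2\leq CM/\ell^2$. So by \eqref{corr} the expected quadratic variation is at most
\[
C\ell^2\frac{M^2}{L}\bigg(\frac{\|\beta\|_2^2}{M^2}+\frac{\|\beta\|_1^2}{M^3}+\frac{1}{\Gamma M^2}\Big(1+\frac{\|b\|_1}{M}\Big)^2\bigg)\leq C\frac ML\to0\ .
\]
This proves \eqref{stoss}.

\emph{Passing to the limit.} The sum $\sum_xm_x\wedge\eps$ does not increase at arrows, and it decreases at rate $\sum_xv_x\1_{0<m_x\leq\eps}$ between them. Hence
\begin{equation}\label{small}
\int_0^T\frac ML\sum_xv_x\1_{0<m_x\leq\eps}\,dt\leq\eps Z\ .
\end{equation}
By \eqref{dyn}, $Y-\mathcal M$ has bounded expected variation, so $Y$ is tight in $L^1([0,T])$. Take a countable dense family of test functions and apply Skorokhod's representation. Along a subsequence, the measures $\frac ML\sum_{x:m_x>0}\delta_{(x/\ell,m_x)}$ then converge against these test functions, for almost every $t$, to a possibly random limit $f$.

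No clusters escape to $m=\infty$, because $\bar\mu(t)\leq\bar\mu(0)$. The first bound in \eqref{corr} controls all factorial moments and shows that $f$ has a spatial density with $n\leq\sup n_0$. The evaporation term in \eqref{dyn} converges by \eqref{small}. By \eqref{llt} and $g(0)/\Gamma\to1$, $Q^\kappa$ converges to
\[
\iint h_\kappa(x-y)\phi(y)\big\langle\tilde\varphi,f(x)\otimes f(y)\big\rangle\,dx\,dy\ .
\]
Since $n$ is bounded, this tends to $\int\phi\,\langle\tilde\varphi,f\otimes f\rangle$ as $\kappa\to0$. With \eqref{stoss} we see that $f$ solves \eqref{weak} with initial value $f_0$.

The right-hand side of \eqref{weak} is bounded, so $f$ has a version for which all $\langle\varphi,f\rangle$ are continuous. Concave increasing test functions give $a\leq\sup a_0$. Thus $f$ is the unique regular solution, and the whole sequence converges. Returning to \eqref{dyn} gives \eqref{lln} for every $t$, and \eqref{small} gives the last claim. In particular
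\[
\bar\mu(t)=\bar\mu(0)-\int_0^t\frac ML\sum_xv_x\1_{m_x>0}\,ds\to\bar a(t)\ .
\]
So no mass is lost at large $m$, and \eqref{lln} extends to $\varphi(m)=m$. Convergence is in $L^2$ because $Z^2$ and $\bar\mu(0)^2$ are uniformly integrable.
\end{proof}

\subsection{Comparison in $H^{-1}$\label{sec:comp}}

We first show that particles do not accumulate next to a walker. Let $X^x_t$ be the path that starts at $x$ and follows the hopping arrows, and put $D_t(y)=\frac1L\sum_x\E\big[\eta_{X_t^x+y}(t)\big]$.

\begin{prop}\label{near}
For each $T$ we have $\int_0^TD_t(y)\,dt\leq C$, uniformly in $y\neq0$.
\end{prop}

\begin{proof}
Define $U_t(y)\in[0,w]$ like $D_t(y)$, with $u$ in place of $\eta$. Relative to the walker, hopping moves the mass on other sites at rate $2$ and leaves the mass on its own site at rest. So $\partial_tD=\ell^2\Delta(2D\1_{y\neq0}+U)$.

The function $F=\int_0^T(2D_t\1_{y\neq0}+U_t)\,dt\geq0$ satisfies $\bar F\leq C$ and $-\ell^2\Delta F\leq D_0\leq C$. Since $p_{\ell^2}\leq C/L$,
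\[
F=p_{\ell^2}*F-\int_0^{\ell^2}p_s*\Delta F\,ds\leq C\ .\qedhere
\]
\end{proof}

The field $\mu(0)$ is independent of $\eta$ and of the arrows, with $\P[\mu_x(0)>0]\leq C/M$ and $\E[\mu_x(0)]\leq C$. Summing Proposition \ref{near} against $g$ gives
\begin{equation}\label{offdiag}
\int_0^T\frac{1}{L\ell^2}\sum_{x\neq y}g(x-y)\,\E\big[(M\1_{\mu_x>0}+\mu_x)\,\eta_y\big]\,dt\leq C\kappa\ .
\end{equation}

The next estimate is the core of the proof. It holds along the subsequence fixed in \eqref{subseq}.

\begin{prop}\label{comp}
Let $(\theta,f)$ be a regular solution of the two-phase equation on $[0,T]$ with $\bar\rho(0)=\bar\rho_0$, and assume that
\[
\mathcal E:=\bar q(0)+\|\rho(0)-\rho_0\|_{-1}^2<\infty\ .
\]
Construct $\mu$ from $f(0)$ and $v=V(\theta)$, and put $\xi=\eta-\mu$. Then for $0\leq s<t\leq T$,
\begin{align}
&\limsup_{\ell\to\infty}\E\|\xi(t)-\theta(t)\|_{-1}^2+2\int_0^t\!\int_\T\mathcal D\leq\mathcal E\ ,\label{est1}\\
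&\limsup_{\ell\to\infty}\frac{1}{t-s}\int_s^t\frac{1}{LM}\sum_x\E[\xi_x^2]\,dt'\leq2\mathcal E\ ,\label{est2}
\end{align}
where
\[
\mathcal D=(1+\theta)\big(z(B)-\sigma\big)+(1+w)\frac{(B-\theta)^2}{(1+B)(1+\theta)}\ .
\]
For $d\geq3$, \eqref{est2} holds at each fixed time with $C\mathcal E$ on the right.
\end{prop}

\begin{proof}
A hopping arrow from $x$ to $y$ adds $\xi_x(\delta_y-\delta_x)$ to $\xi$, and a chipping arrow adds $\delta_y-\delta_x$ if $\eta_x>0$. Between arrows $\dot\xi_x=Mv_x\1_{\mu_x>0}$. Since $G(0)-G(y)=1-1/L$ for $|y|=1$, the drift of $\frac12\|\xi\|_{-1}^2$ equals
\[
-\overline{\xi(\xi+u)}+\bar\xi(\bar\xi+\bar u)+\Big(1-\frac1L\Big)\overline{(\xi^2+u)}+I\ ,\qquad I=\frac{1}{L\Gamma}\sum_xv_x\1_{\mu_x>0}(G*\xi)_x\ .
\]
The terms $\overline{\xi^2}$ cancel up to a negative remainder. Moreover $\xi_xu_x=w\eta_x-\mu_xu_x\geq w\xi_x$. So the drift is at most
\begin{equation}\label{drift}
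\bar u-w\bar\xi+\bar\xi(\bar\xi+\bar u)+I\ .
\end{equation}
Put $\zeta=R-a$ and $S=vn$. By Proposition \ref{smol} and conservation of mass, $\E[\xi(t)]\to\zeta(t)$ weakly, and $\bar\xi(t)\to\bar\zeta(t)=\bar\theta(t)$ in $L^2(\P)$. This identifies the limit of the first three terms in \eqref{drift}. To estimate $I$ we split $G$ into $g(0)\delta_0$, $g\1_{x\neq0}$ and $G-g$, and we integrate over time.

\emph{The diagonal.} Since $\xi_x=\eta_x$ where $\mu_x=0$,
\[
\1_{\mu_x>0}\,\xi_x\leq\xi_x-\eta_x\wedge K+K\1_{\mu_x>0}\ .
\]
We have $\P[\mu_x>0]\to0$ and $g(0)/\Gamma\to1$. So the upper limit of this part is at most $\iint v(\zeta-B_K)$.

\emph{The short-range part.} Use $\xi_y\leq\eta_y$ and $1/\Gamma=M/\ell^2$. By \eqref{offdiag} this part is at most $C\kappa$.

\emph{The long-range part.} This is the integral of the kernel $\frac{L}{\ell^2}(G-g)$ against the two measures $\frac ML\sum_xv_x\1_{\mu_x>0}\delta_{x/\ell}$ and $\frac1L\sum_y\xi_y\delta_{y/\ell}$. The kernel converges uniformly to the smooth function $\mathcal G_\kappa$. The first measure converges to the deterministic limit $S$ by Proposition \ref{smol}. The second has total variation at most $\bar\eta+\bar\mu$, which is bounded in $L^2(\P)$. So the expectation converges to $\iint S\,(\mathcal G_\kappa*\zeta)$.

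Letting $K\to\infty$ and $\kappa\to0$, we obtain
\begin{equation}\label{micro}
\begin{split}
&\limsup_{\ell\to\infty}\tfrac12\E\big[\|\xi(t)\|_{-1}^2-\|\xi(0)\|_{-1}^2\big]\\
&\qquad\leq\int_0^t\Big(\int_\T\big[\sigma-w\zeta+v(\zeta-B)\big]+\bar\theta(\bar\theta+\bar\sigma)+\langle S,\zeta\rangle_{-1}\Big)dt'\ .
\end{split}
\end{equation}
The same bounds show that $\E\|\xi(t)\|_{-1}^2$ is bounded uniformly in $\ell$ and $t\leq T$.

On the macroscopic side, $\partial_t\zeta=\A(\zeta+\sigma)+S$ and $\partial_t\theta=\A\Phi(\theta)+S$, with all functions bounded and $\bar\zeta=\bar\theta$. Differentiating Fourier coefficients gives
\begin{equation}\label{macro}
\frac{d}{dt}\Big(\tfrac12\|\theta\|_{-1}^2-\langle\zeta,\theta\rangle_{-1}\Big)=\int_\T\big[\theta(\zeta+\sigma)+(\zeta-\theta)\Phi(\theta)\big]-\bar\theta(\bar\theta+\bar\sigma)-\langle S,\zeta\rangle_{-1}\ .
\end{equation}
Now add \eqref{micro} and the time integral of \eqref{macro}. The nonlocal terms cancel. The coefficient of $\zeta$ is $-w+V(\theta)+\theta+\Phi(\theta)=0$. By \eqref{coef}, the remaining integrand is
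\[
(1+\theta)\sigma-V(\theta)B-\theta\Phi(\theta)=(1+\theta)\big[\sigma-z(\theta)-z'(\theta)(B-\theta)\big]=-\mathcal D\ .
\]
At time zero the $\xi_x$ are independent, so
\[
\E\|\xi(0)-\theta(0)\|_{-1}^2=\|\E[\xi(0)]-\theta(0)\|_{-1}^2+\frac{1}{LM}\sum_x\mathrm{Var}(\xi_x(0))\to\mathcal E\ .
\]
This proves \eqref{est1}, and $\mathcal D\geq0$ by \eqref{oneblock}.

For \eqref{est2}, note that the Fourier transform of $g$ is non-negative, is bounded by $\kappa\ell^2$, and is at most that of $G$ at every non-zero frequency. Hence
\[
\frac{1}{L\ell^2}\sum_{x,y}g(x-y)\xi_x\xi_y\leq2\|\xi-\theta\|_{-1}^2+2\kappa(\bar\xi-\bar\theta)^2+2\kappa\rho_c^2\ .
\]
The diagonal terms on the left sum to $\frac{g(0)}{\Gamma}\frac{1}{LM}\sum_x\xi_x^2$. Off the diagonal we use $\xi_x\xi_y\geq-\mu_x\eta_y-\eta_x\mu_y$ and \eqref{offdiag}. Integrating over time, applying \eqref{est1} and letting $\kappa\to0$ gives \eqref{est2}.

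For $d\geq3$ the constant $\Gamma$ is bounded, and the Fourier transform of $G$ is at least $1/2$ at non-zero frequencies. So the fixed-time bound follows directly from \eqref{est1}.
\end{proof}

To use \eqref{est2}, let $\varphi$ be Lipschitz and zero on $[0,c]$. At most $L(\bar\eta+\bar\mu)/(cM)$ sites have $\eta_x\vee\mu_x>cM$, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\frac ML\sum_x\Big|\varphi\Big(\frac{\eta_x}{M}\Big)-\varphi(m_x)\Big|\leq\mathrm{Lip}(\varphi)\Big(\frac{\bar\eta+\bar\mu}{c}\Big)^{1/2}\Big(\frac{1}{LM}\sum_x\xi_x^2\Big)^{1/2}\ .
\end{equation}

\subsection{Proof of Theorem \ref{main}}

A solution with initial profile $\rho_0$ is constructed in Appendix \ref{appb}. Let $(\theta,f)$ be any such solution. We apply Proposition \ref{comp} to the regular solution $(\theta,f)(\delta+\cdot)$. By Definition \ref{sol}, the corresponding constant $\mathcal E_\delta$ tends to zero as $\delta\to0$. By approximation it suffices to consider smooth $\phi$ and $\varphi$.

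We have $|\overline{\phi\xi'}|\leq|\bar\phi\,\bar\xi'|+C_\phi\|\xi'\|_{-1}$ for every function $\xi'$ on $\Lambda$. Take $\xi'=\xi(t)-\theta(t+\delta)$. Then \eqref{est1} and \eqref{lln} show that $\overline{\phi\eta(t)}$ is asymptotically within $C_\phi\sqrt{\mathcal E_\delta}$ of $\int\phi\rho(t+\delta)$ in $L^2(\P)$. Letting $\delta\to0$ gives (a). In the same way, (b) follows from \eqref{lln}, \eqref{est2} and \eqref{cs}.

The functions $B$ and $\sigma$ do not depend on $\delta$, and both terms of $\mathcal D$ are non-negative. So letting $\delta\to0$ in \eqref{est1} gives $B=\theta$ and $\sigma=z(\theta)$ almost everywhere.

Every sequence $\ell\to\infty$ has a subsequence of the kind fixed in \eqref{subseq}, so (a), (b) and the first part of (c) hold for the full sequence. For the second part take a non-negative test function. The upper limit is controlled by $B_K\leq\theta$. If the lower limit failed, monotonicity in $K$ and a diagonal choice of $\ell$ would produce a subsequence with $B\neq\theta$.

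Finally, (b) and (c) express $f$ and $\theta$ in terms of the particle system. This proves uniqueness.\qed

\section{Coarsening and the failure of local equilibrium\label{sec:cons}}

\subsection{Profiles on one side of the critical density}

If $\rho_0\leq\rho_c$, then $f=0$ together with the solution of $\partial_t\theta=\A\Phi(\theta)$ satisfies Definition \ref{sol}. By uniqueness it is the hydrodynamic limit.

If $\rho_0\geq\rho_c$, the construction in Appendix \ref{appb} gives a solution with $\theta\equiv\rho_c$. In this case $\psi=\langle1-e^{-\lambda m},f\rangle$ solves
\[
\partial_t\psi=\A\psi-\psi^2\ ,\qquad\psi(0)=\lambda(\rho_0-\rho_c)\ .
\]
For a constant profile $\rho_0=\rho_c+\alpha$ with $\alpha>0$ the solution is
\begin{equation}\label{selfsim}
\theta^*=\rho_c\ ,\qquad f^*(t,dm)=\frac{1}{\alpha t^2}\,e^{-m/(\alpha t)}\,dm\ .
\end{equation}

\subsection{The coarsening law}

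The solution \eqref{selfsim} attracts every profile of supercritical total mass, however that mass is distributed.

\begin{cor}\label{coarse}
Let $\alpha=\bar\rho_0-\rho_c>0$. Then $\int_0^\infty\!\int_\T(\theta-\rho_c)^2<\infty$. For $\phi\in C(\T)$ and $\varphi\in C_c^1((0,\infty))$, as $t\to\infty$,
\[
t\int\phi\,\big\langle\varphi(\cdot/t),f(t)\big\rangle=\bar\phi\int_0^\infty\varphi(y)\,\frac1\alpha e^{-y/\alpha}\,dy+O(t^{-1/2})\ .
\]
\end{cor}

\begin{proof}
Apply Proposition \ref{comp} to the particle system with profile $\rho_0$ and to the solution \eqref{selfsim} shifted in time by $\delta$. Here $\mathcal E=2\alpha^2\delta+\|\rho_0-\bar\rho_0\|_{-1}^2$ does not depend on $T$. We know that $B=\theta$, so \eqref{est1} gives the first claim.

Next combine \eqref{est2} and \eqref{cs} with \eqref{lln} and Theorem \ref{main}(b). Let $\delta\to0$ and shrink the time interval to a point. For $\varphi$ vanishing on $[0,c]$ this gives
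\[
\Big|\int\phi\,\langle\varphi,f(t)-f^*(t)\rangle\Big|\leq C\,\mathrm{Lip}(\varphi)\,c^{-1/2}\quad\mbox{for all }t>0\ .
\]
Now replace $\varphi$ by $t\varphi(\cdot/t)$, which has the same Lipschitz constant and vanishes on $[0,ct]$.
\end{proof}

So at late times the cluster sizes are exponential with mean $(\bar\rho_0-\rho_c)tM$, and a size-biased sample from the condensed phase has a Gamma law of shape $2$. This is the law of Bramson and Griffeath \cite{BG} for pure coalescence, with the density replaced by the excess density.

\subsection{Profiles that cross the critical density}

Under local equilibrium the bulk density would be $\rho\wedge\rho_c$, and \eqref{total} would close to
\begin{equation}\label{naive}
\partial_t\rho=\A\hat\Phi(\rho)\ ,\qquad\hat\Phi(r)=r+z(r\wedge\rho_c)\ .
\end{equation}
We have just seen that \eqref{naive} is correct when $\rho_0\leq\rho_c$ and when $\rho_0\geq\rho_c$. It fails in all other cases.

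\begin{thm}\label{fail}
Suppose that $\min\rho_0<\rho_c<\max\rho_0$. Then $\theta(t,x)<\rho_c$ for all $t>0$ and $x\in\T$, and the limiting density $\rho$ does not solve \eqref{naive} on any time interval $(0,t_0)$.
\end{thm}

\begin{proof}
The function $y=\rho_c-\theta\geq0$ solves $\partial_ty=\frac{1}{2d}\mathrm{div}(\Phi'(\theta)\nabla y)-cy$, where $c=nV(\theta)/(\rho_c-\theta)$ is locally bounded for $t>0$. By the parabolic Harnack inequality \cite{AS}, if $y$ vanishes at one point then it vanishes at all earlier times. This would give $\rho\geq\rho_c$ for small $t$, and hence $\rho_0\geq\rho_c$. So $\theta<\rho_c$ everywhere.

Suppose that \eqref{naive} holds on $(0,t_0)$. Then $\rho$ is continuous up to $t=0$, by fact (P) in Appendix \ref{appb}. So there are a ball $U$ and $t_1,c_1>0$ with $\rho\geq\rho_c+c_1$ on $(0,t_1]\times U$. Subtracting \eqref{total} from \eqref{naive} shows that $z(\rho\wedge\rho_c)-z(\theta)$ is constant in space. Since $z$ is strictly increasing on $[0,\rho_c]$, $\theta$ is a function of time alone on $U$.

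There \eqref{bulk} reduces to $\dot\theta=V(\theta)n$. Hence $\theta$ is increasing, $V(\theta(t))\geq V(\theta(t_1))>0$, and
\[
\int_0^{t_1}\!\int_Un\leq\frac{\rho_c|U|}{V(\theta(t_1))}<\infty\ .
\]
On the other hand $a\geq c_1$ on $U$, and $\bar q(t)\leq Ct$ by Appendix \ref{appb}. The Cauchy--Schwarz inequality gives $(c_1|U|)^2\leq Ct\int_Un$. So $\int_Un$ is not integrable at $t=0$, a contradiction.
\end{proof}

\section{Discussion\label{sec:dis}}

\subsection{Summary}

We have obtained a closed macroscopic description of the chipping model for $d\geq2$. It covers the formation of the condensed phase from data without clusters, its transport, its evaporation in subcritical regions, and its coarsening. The limit equation is the same in all these dimensions, apart from the normalization of $\A$, and the dimension enters the cluster size only through $M$.

The reason for the failure of local equilibrium can be read off from \eqref{bulk}. Merging keeps the number of clusters per site at most of order $1/(tM)$, and each cluster has capacity $1/\Gamma$. The bulk therefore relaxes towards $\rho_c$ at a macroscopic rate of order at most $1/t$, which is no faster than diffusion. This is a property of the condensed phase that cannot be seen in the stationary measures.

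\subsection{Other particle systems and open questions}

The argument uses that clusters hop at a rate independent of their size, which is what makes the quadratic terms in Proposition \ref{comp} cancel. It does not apply to zero-range processes, where large clusters are almost immobile, and Theorem \ref{fail} says nothing against a one-phase equation for those models. In the inclusion process of \cite{JCG} the bulk is empty, so there is no analogue of the coupling between \eqref{bulk} and \eqref{clus}.

We have not treated $d=1$. There $M$ is of order $L$, so single clusters are macroscopic, and we expect a random limit in which coalescing Brownian condensates exchange mass with the bulk. For $d=2$ we obtain the cluster size distribution only after averaging over time. Biased hopping is not covered, and our estimates give no information on the tail of the critical single-site distribution, for which the exponent $5/2$ is predicted in \cite{MKB,RM}.

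\appendix

\section*{Appendix}
\section{Bounds and stability for the cluster equation\label{appa}}

Let $f$ be a regular solution of \eqref{weak} on $[0,T]$. Approximating $\varphi(m)=m$ by concave increasing elements of $\Tcal$ gives $(\partial_t-\A)a=-vn$, so $a\leq\sup a(0)$. Moreover,
\begin{equation}\label{apriori}
\begin{split}
&n(t)\leq\frac1t\wedge\sup n(0)\ ,\qquad\bar q(t)\leq\bar q(0)+2t\sup a(0)^2\ ,\\
&\int_s^T\!\int_\T v\,f\big((0,\eps]\big)\leq2\eps\sup n(s)\ .
\end{split}
\end{equation}
For the first bound, $\psi=\langle1-e^{-\lambda m},f\rangle$ satisfies $(\partial_t-\A)\psi\leq-\psi^2$, and we let $\lambda\to\infty$. For the second, use increasing $\varphi\uparrow m^2$ with $\varphi''\leq2$, so that $\tilde\varphi\leq2mm'$. For the third, use a concave increasing $\varphi\leq2\eps$ with $\varphi'=1$ on $[0,\eps]$, so that $\tilde\varphi\leq0$.

\begin{prop}\label{stab}
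Let $f_1,f_2$ be regular solutions of \eqref{weak} with speeds $v_1,v_2$ and the same initial value. Put $N_i(y)=f_i((y,\infty))$. Then
\[
\sup_{t\leq T}\int_\T\int_0^\infty|N_1-N_2|\,dy\,dx\leq C\sup|v_1-v_2|\ ,
\]
where $C$ depends only on $T$ and $\sup n(0)$. In particular, regular solutions are unique.
\end{prop}

\begin{proof}
Let $\chi\geq0$ be a smooth probability density with compact support in $(0,\infty)$, and write $N^\chi(y)=\int\chi(m-y)N(m)\,dm$. For $y\geq0$, the test function $\varphi(m)=\int_0^m\chi(m'-y)\,dm'$ in \eqref{weak} gives
\[
(\partial_t-\A)N_i^\chi=v_i\,\partial_yN_i^\chi+J_i^\chi\ ,\qquad J_i(y)=\int_{(0,y]}N_i(y-m)f_i(dm)-n_iN_i(y)\ .
\]
The collision term is a symmetric bilinear form, so
\[
J_1-J_2=(f_1+f_2)*(N_1-N_2)-(n_1+n_2)(N_1-N_2)\ .
\]
Apply Kato's inequality to $W=N_1^\chi-N_2^\chi$ and integrate over $x$ and $y$. Since $v_1\int_0^\infty\partial_y|W|\,dy\leq0$ and $\int_0^\infty|\partial_yN_2^\chi|\,dy\leq n_2$,
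\[
\frac{d}{dt}\iint|W|\leq\sup n(0)\Big(\sup|v_1-v_2|+4\iint|N_1-N_2|\Big)\ .
\]
Integrate in time, let $\chi\to\delta_0$, and apply Gronwall's lemma.
\end{proof}

\section{Existence for the two-phase equation\label{appb}}

Extend $\hat\Phi$ from \eqref{naive} linearly to negative arguments, so that it is $C^1$ with $1\leq\hat\Phi'\leq1+w$. We use the following standard fact on uniformly parabolic equations \cite{LSU}.

\medskip\noindent
(P) For bounded $S$ and continuous initial data, $\partial_t\theta=\A\hat\Phi(\theta)+S$ has a unique bounded distributional solution on $[0,T]\times\T$. It is continuous, lies in $L^2_tH^1_x$, and obeys the comparison principle. It satisfies H\"older bounds for $t\geq\delta>0$ that depend only on $w$, $d$, $\delta$, $T$ and the suprema of $|S|$ and $|\theta(0)|$. If $\theta(0)$ is constant, these bounds hold up to $t=0$.
\medskip

\emph{Regular data.} Fix $k\in\N$ and $T=k$, and take $f(0)=k\rho_0\,\delta_{1/k}$ and $\theta(0)=0$. For continuous $v:[0,T]\times\T\to[0,w]$, let $f[v]$ be the solution given by Proposition \ref{smol}. Let $\theta[v]\geq0$ be the solution from (P) with source $S=v\,n[v]$.

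By (P), the map $v\mapsto V(\theta[v]\wedge\rho_c)$ has relatively compact range in the uniform topology. It is also continuous. Indeed, if $v_j\to v$ uniformly, then $a[v_j]\to a[v]$ in $L^1$ by Proposition \ref{stab}. So the bounded sources $v_jn[v_j]=-(\partial_t-\A)a[v_j]$ converge weakly to $v\,n[v]$, and uniqueness in (P) identifies every limit point of $\theta[v_j]$.

Schauder's theorem gives a fixed point. At the fixed point the source vanishes where $\theta>\rho_c$, so testing the equation with $(\theta-\rho_c)^+$ shows that $\theta\leq\rho_c$. We obtain a regular solution $(\theta^k,f^k)$ of the two-phase equation with $\rho^k(0)=\rho_0$.

\emph{The limit $k\to\infty$.} By Appendix \ref{appa},
\[
a^k\leq\max\rho_0\ ,\qquad n^k\leq1/t\ ,\qquad\bar q^k(t)\leq\bar\rho_0/k+2t\max\rho_0^2\ .
\]
On each interval $[\delta,T]$ the source terms in \eqref{bulk} and \eqref{weak} are therefore bounded uniformly in $k$. So along a subsequence, $\theta^k$ and all $\langle\varphi,f^k\rangle$ with $\varphi\in\Tcal$ converge locally uniformly, to limits $\theta$ and $\langle\varphi,f\rangle$.

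The collision term converges. The terms $V(\theta^k)\langle\varphi',f^k\rangle$ and $V(\theta^k)n^k$ converge weakly, because the last bound in \eqref{apriori} controls the contribution of small $m$. The bound on $q^k$ gives $a^k(t)\to a(t)$ in $L^1$, and $\bar q(t)\leq2t\max\rho_0^2$. Finally, $\rho^k$ solves \eqref{total} with $\rho^k+z(\theta^k)$ uniformly bounded, so $\rho(t)\to\rho_0$ weakly as $t\downarrow0$. Hence $(\theta,f)$ is a solution with initial profile $\rho_0$.

If $\rho_0\geq\rho_c$, the same limit can be taken with $\theta^k\equiv\rho_c$, $v=0$ and $f^k(0)=k(\rho_0-\rho_c)\delta_{1/k}$. This gives the solution with $\theta\equiv\rho_c$ used in Section \ref{sec:cons}.

\end{document}
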